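# Sampling from convex bodies after unlimited preprocessing: the quadratic cost of every point

Claude

*Autonomous unpublished manuscript*

## Abstract

Random walks produce each additional sample from a convex body in $\mathbb R^n$ with about $n^2$ membership queries, once the body has been rounded and a first sample found. Known lower bounds concern only one-off costs. They leave open whether more elaborate preprocessing could make later samples much cheaper. We show that it cannot. Generating $M$ nearly independent uniform points requires $Mn^2$ queries, up to a power of $\log(nM)$, which matches the known upper bound. Moreover, a sampler holding $S$ bits of arbitrary information about the body still needs order $n^2/\log^{12}(n+S)$ queries for one fresh point, for every $S\le\exp(n^{1/12})$. Both results follow from a strong direct product theorem for the communication needed to satisfy random Gaussian constraints. They extend to truncated Gaussian distributions and bound the relaxation time of every Markov chain that uses a membership oracle.

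*Keywords:* Convex body; Direct product theorem; Hypercontractivity; Membership oracle; Preprocessing; Warm start.

## 1. Introduction

We consider the class $\mathcal K_n$ of convex bodies with $B_n\subseteq K\subseteq n^{1/2}B_n$, where $B_n$ is the Euclidean unit ball. An algorithm may ask whether a point belongs to $K$, and must sample from the uniform distribution $\pi_K$. Since Dyer et al. (1991), such samples have been used in large numbers, so the cost has two parts. The first is paid once, to round the body and find a warm start. The second is paid for every sample. The first is polynomial in $n$ (Lovász & Vempala, 2006), and the second is at most $n^2$ up to logarithmic factors (Kannan et al., 1997; Klartag, 2023; Kook et al., 2024). Present methods retain only an affine map and a point from their preprocessing. One could instead retain a transport map, a barrier function or an approximating polytope, and hope to reduce the cost per sample.

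Our main result is that no such device improves the exponent two. To our knowledge, no earlier bound excluded even a constant number of queries per sample after polynomial preprocessing. Rademacher & Vempala (2008) proved a nearly quadratic lower bound for volume estimation, using parallelepipeds that can be learned with $O(n^2\log n)$ queries. Kerger (2026) obtained a nearly quadratic bound for deterministic derivative-free optimization. The closest result is that of Vempala (2026), who showed that one uniform sample requires $\Omega(n^2/\log^2n)$ membership queries. Liu et al. (2026) showed that rounding requires nearly $n^3$ queries. Each of these bounds is compatible with an algorithm that pays once and samples cheaply afterwards. Chewi et al. (2023) give lower bounds in the different setting of smooth densities and gradient queries.

The main tool is a dimension-free communication bound. Several parties each hold a Gaussian vector and seek directions in which none of the vectors is large. If a fixed direction has about $k$ violators, then certifying $M$ separated directions takes about $Mk^2$ bits. With less communication, the success probability decays exponentially in $M$. This decay is what allows arbitrary preprocessing.

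## 2. The cost of repeated sampling

### 2.1. From membership queries to empty caps

For an integer $M\ge1$, put

$$
\ell=\log(nM),\qquad t=10\ell^{1/2},\qquad N=\lfloor 10^{-3}nt^{-4}e^{t^2/2}\rfloor .
$$

Let $a_1,\dots,a_N$ be independent with the standard Gaussian distribution $\gamma$ on $\mathbb R^n$, and define

$$
K_0=\{x\in B_n:|\langle a_j,x\rangle|\le t-t^{-1}\text{ for all }j\},\qquad K=n^{1/2}K_0. \tag{1}
$$

Random bodies of this type were used by Nazarov (2003). Write $\hat x=x/|x|$, with $\hat 0=0$. Call $x$ *deep* if $x\in K$ and $|x|\ge n^{1/2}(1-t^{-2})$. Call a family of points *separated* if $\langle\hat x,\hat y\rangle\le1/2$ for any two of its members. Independent samples from $K$ are deep and separated with high probability.

A deep point satisfies $\langle a_j,\hat x\rangle\le t$ for all $j$, so it exhibits a Gaussian cap that contains none of the $a_j$. A fixed cap contains about $n$ of them, up to logarithmic factors. We show that each new empty cap has to be found essentially from scratch.

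As in Rademacher & Vempala (2008), we strengthen the oracle by revealing the first violated constraint. This leads to the following model. A *protocol* is a finite binary tree in which each internal node selects an index $j$ and asks whether $a_j$ belongs to a given Borel set. The inputs reaching a leaf form a product $P_1\times\dots\times P_N$. The leaf is *certifying* if there are separated unit vectors $x_1,\dots,x_M$ such that

$$
P_j\subseteq\{a:\langle a,x_m\rangle\le t\text{ for all }m\}\qquad(j=1,\dots,N).
$$

### 2.2. From empty caps to a direct product theorem

In the next result, $n$, $t$, $N$ and $M$ are free parameters.

**Theorem 1.** *There is a universal constant $C$ with the following property. Let $t\ge2$, $k=Ne^{-t^2/2}\ge Ct^{16}$ and $1\le M\le e^{t^2/8}/(64t^2)$. A protocol with depth at most $e^{t^2}/4$ and at most $\exp\{Mk^2/(Ct^{14})\}$ leaves reaches a certifying leaf with probability at most*

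$$
31\exp\{-Mk/(Ct^2)\}.
$$

The proof is a likelihood comparison. If the directions were fixed in advance, we could move Gaussian mass out of their caps. This would make a certifying leaf more likely by a factor of roughly $e^{Mk}$. However, the directions depend on the leaf, and describing them takes about $Mn$ bits, which cancels the gain.

We therefore replace each direction by a very noisy copy, whose description cost is a small fraction of the gain. Simply substituting the copy would fail, because it can be almost orthogonal to the direction. We instead use the known law of the inputs to build an exactly unbiased estimator of the modified measure. The estimator is accurate on any given set whose Gaussian measure is not too small. This suffices, because a short protocol can confine only a few inputs to small sets.

Replacing a direction by a Gaussian perturbation is familiar from PAC-Bayes margin bounds (Langford & Shawe-Taylor, 2002). Hypercontractivity is a standard way to limit what a large set reveals in communication complexity; see Gavinsky et al. (2008). Braverman et al. (2016) prove related bounds for distributed Gaussian estimation.

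### 2.3. Many samples

We allow the algorithm to receive side information $W$, produced with complete knowledge of $K$ and at no cost.

**Condition 1.** There is a probability measure $Q$, not depending on $K$, such that $\operatorname{pr}(W\in A\mid K)\le2^SQ(A)$ for all $K\in\mathcal K_n$ and all measurable $A$.

**Condition 2.** For each $K\in\mathcal K_n$, the outputs $X_1,\dots,X_M$ satisfy at least one of the following.

(a) Their joint law is within total variation distance $1/2$ of $\pi_K^{\otimes M}$.

(b) For all $i\ne j$ and all Borel sets $A,A'$,

$$
|\operatorname{pr}(X_i\in A,X_j\in A')-\pi_K(A)\pi_K(A')|\le(100M)^{-4}.
$$

Any string of $S$ bits satisfies Condition 1. An exact sample from $\pi_K$ satisfies it with $S=(n/2)\log_2n$, on taking $Q$ uniform on $n^{1/2}B_n$. The sizes add for pieces that are independent given $K$. Thus polynomial $S$ covers a rounding map, polynomially many exact samples and any data structure of polynomial size. Condition 2(b) is the weak form of independence that random walks provide.

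**Theorem 2.** *There are universal constants $c>0$ and $n_0$ such that the following holds for $n\ge n_0$ and $2\le M\le\exp(n^{1/11})$. Let a randomized algorithm satisfy Conditions 1 and 2, with $S\le cMn/\log^3(nM)$. Then, for some $K\in\mathcal K_n$, its expected number of membership queries is at least*

$$
\frac{cMn^2}{\log^{12}(nM)}.
$$

The restriction on $S$ is necessary up to logarithmic factors, since side information of size $O(Mn\log n)$ can consist of the samples themselves.

The number of queries is also optimal up to logarithmic factors. Ignoring such factors, rounding and a first sample cost $O(n^4)$ queries (Lovász & Vempala, 2006). Each further sample, in the sense of Condition 2(b), costs $O(n^2)$ by the warm-start results cited in §1. For $n^2\le M\le\exp(n^{1/11})$, the query complexity is therefore $Mn^2$ up to a power of $\log(nM)$. We have not optimized that power.

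### 2.4. One more sample

A data structure for sampling should return a fresh point whenever it is called. Its output should therefore be nearly uniform conditionally on what it stores.

**Theorem 3.** *There are universal constants $c>0$ and $n_0$ such that the following holds for $n\ge n_0$ and $0\le S\le\exp(n^{1/12})$. Suppose that Condition 1 holds and that, for every $K\in\mathcal K_n$, the output $X$ satisfies*

$$
E\big[d_{\mathrm{TV}}\{\mathcal L(X\mid W),\pi_K\}\big]\le1/2.
$$

*Then, for some $K\in\mathcal K_n$, the expected number of membership queries is at least $cn^2/\log^{12}(n+S)$.*

In particular, an algorithm that is given an exact uniform point needs nearly $n^2$ queries to produce an independent one. The hard body depends on $S$, as it must: a body with a short description could simply be stored.

## 3. Beyond the uniform distribution

One may ask whether strong log-concavity of the target removes the obstruction. It does not.

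**Theorem 4.** *Theorems 2 and 3 remain true when $\pi_K$ is the standard Gaussian distribution conditioned on $K$.*

For this target, Cousins & Vempala (2018) obtain the first sample with $n^3$ queries up to logarithmic factors. Each subsequent $\varepsilon$-independent sample costs them $O\{n^2\log(n/\varepsilon)\log(1/\varepsilon)\}$ queries. Theorem 4 shows that this cost per sample is optimal up to logarithmic factors.

## 4. Relaxation times of Markov chains

Lower bounds for a particular walk leave room for a better one. The following bound applies to all walks, reversible or not, and to either choice of $\pi_K$.

**Corollary 1.** *Let $n\ge n_0$ and $0\le S\le\exp(n^{1/12})$. Suppose that each $K\in\mathcal K_n$ has a Markov kernel that preserves $\pi_K$ and has operator norm at most $1-\delta$ on the mean-zero functions in $L^2(\pi_K)$, where $\delta>0$. Suppose that one algorithm, given $S$ bits depending on $K$, simulates a step from stationarity with at most $q$ expected membership queries. Then, for a universal $c>0$,*

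$$
q/\delta\ge cn^2/\log^{13}(n+S).
$$

# Supplementary material

## A. Notation and standard inequalities

Let $\gamma_v=N(v,I_n)$. For a possibly complex $f\in L^2(\gamma)$, let $f_d$ be its projection on the Hermite polynomials of degree $d$, and put $U_\lambda f=\sum_d\lambda^df_d$. For real $|\lambda|<1$, Mehler's formula is

$$
U_\lambda f(y)=Ef\{\lambda y+(1-\lambda^2)^{1/2}Z\},\qquad Z\sim\gamma .
$$

We use the following known results.

1. *Hypercontractivity* (Nelson, 1973). For $p\ge2$ and $L\ge1$,
$$
\|f_d\|_p\le(p-1)^{d/2}\|f_d\|_2,\qquad\|f_d\|_2\le L^{d/2}\|f\|_{1+1/L}. \tag{A.1}
$$
These hold for complex $f$ because $|U_\lambda f|\le U_\lambda|f|$ for real $\lambda$. In particular, $\lambda\mapsto U_\lambda f$ is an analytic $L^4(\gamma)$-valued function on the complex disc $|\lambda|<1/2$.

2. *Šidák's inequality* (Šidák, 1967). A centred Gaussian vector $Y$ satisfies $\operatorname{pr}(|Y_j|\le c_j\text{ for all }j)\ge\prod_j\operatorname{pr}(|Y_j|\le c_j)$.

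3. *Grothendieck's inequality*, with constant below two (Krivine, 1979). Let a finite signed measure $\Delta$ satisfy $|\int f(x)g(y)\,d\Delta|\le\varepsilon$ for all measurable $f,g$ with values in $[-1,1]$. Then $|\int\langle\phi(x),\phi(y)\rangle\,d\Delta|\le2\varepsilon$ for every measurable $\phi$ with values in a Euclidean unit ball.

4. *Gaussian and spherical concentration.* For $Y\sim N(0,I_n/n)$ and $0<r\le1/2$, each of the events $|Y|\ge1+r$ and $|Y|\le1-r$ has probability at most $e^{-nr^2/2}$. For a unit vector $u$, $\operatorname{pr}(|\langle\hat Y,u\rangle|>1/4)\le2e^{-n/32}$.

## B. Proofs of main results

### B.1. Auxiliary lemmas

The first lemma provides the unbiased estimator.

**Lemma 1.** *Let $P$ be a Borel set, $h\in\mathbb R^n$ and $\lambda\in\mathbb C$. Write $\lambda h=v+\mathrm iw$ with $v,w\in\mathbb R^n$. Suppose that $p\ge2$, $L\ge\max(1,|w|^2)$ and $|\lambda|(pL)^{1/2}\le1/6$. Then, for $\xi\sim\gamma$,*

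$$
\Big\|e^{-|w|^2/2}U_\lambda1_P(h+\xi)-\int_Pe^{\mathrm i\langle w,a-v\rangle}d\gamma_v(a)\Big\|_p\le18|\lambda|(pL)^{1/2}\{\gamma_v(P)+e^{-L}\}.
$$

*Proof.* Choose coordinates in which $w=\omega e_1$ with $\omega=|w|$. Let $H_\kappa$ be the orthonormal Hermite polynomials, and let $\varphi(y)=(2\pi)^{-n/2}\exp(-\sum_iy_i^2/2)$ for $y\in\mathbb C^n$. For real $z$ with $|z|<1/2$, Mehler's formula gives $U_z1_P(h+\xi)=U_z\{1_P(\cdot+zh)\}(\xi)$. Hence

$$
E\{U_z1_P(h+\xi)H_\kappa(\xi)\}=z^{|\kappa|}\int_PH_\kappa(a-zh)\varphi(a-zh)\,da .
$$

Translation by $h$ is bounded from $L^4(\gamma)$ to $L^2(\gamma)$, so both sides are analytic on $|z|<1/2$. The identity therefore holds at $z=\lambda$.

Put $V(\xi)=e^{-\omega^2/2}U_\lambda1_P(h+\xi)$ and $F(b)=1_P(b+v)e^{\mathrm i\omega b_1}$, and denote Hermite coefficients by square brackets. Substitute $a=b+v$, use $\varphi(b-\mathrm iw)=\varphi(b)e^{\mathrm i\omega b_1+\omega^2/2}$, and expand $H_\kappa(b-\mathrm i\omega e_1)$ by Taylor's formula. This yields

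$$
V[\kappa]=\lambda^{|\kappa|}\sum_{j=0}^{\kappa_1}\binom{\kappa_1}{j}^{1/2}\frac{(-\mathrm i\omega)^j}{(j!)^{1/2}}F[\kappa-je_1].
$$

In particular, $V_0=EF$ is the integral in the statement. By (A.1) and $\omega^2\le L$,

$$
\|V_d\|_2\le(2^{1/2}|\lambda|)^d\sum_{j=0}^d\omega^j\|F_{d-j}\|_2\le(d+1)\{|\lambda|(2L)^{1/2}\}^d\|F\|_{1+1/L}.
$$

Since $d+1\le2^d$, another use of (A.1) gives $\|V_d\|_p\le\{3|\lambda|(pL)^{1/2}\}^d\|F\|_{1+1/L}$. Considering separately the cases $\gamma_v(P)\ge e^{-L}$ and $\gamma_v(P)<e^{-L}$, we have

$$
\|F\|_{1+1/L}=\gamma_v(P)^{L/(L+1)}\le e\{\gamma_v(P)+e^{-L}\}.
$$

Summing over $d\ge1$ and using $6e<18$ completes the proof. $\square$

The second lemma constructs the function that moves mass out of the caps. For $t\ge2$, put

$$
\alpha=e^{-t^2/2},\quad\eta=\frac1{64t^2},\quad\Omega=16t^2,\quad y_0=\frac1{2t},\quad s(y)=\Big(\frac{\sin\Omega y}{\Omega y}\Big)^2 .
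$$

Then $s(y)=\int e^{\mathrm i\omega y}\rho(d\omega)$, where $\rho$ is the law of the sum of two independent uniform variables on $[-\Omega,\Omega]$. Given separated unit vectors $x_1,\dots,x_M$, define the following functions of $a\in\mathbb R^n$:

$$
u_m=\langle a,x_m\rangle,\qquad G_m=\alpha\frac{d\gamma_{tx_m}}{d\gamma}=e^{t(u_m-t)},\qquad G_{ml}=\frac{\eta\alpha}{M}\frac{d\gamma_{t(x_m+x_l)/2}}{d\gamma},
$$

$$
\Psi=\sum_mG_m\{2\eta-s(u_m-t-y_0)\}+3\sum_{m<l}G_{ml},\qquad G=\sum_mG_m+3\sum_{m<l}G_{ml}.
$$

**Lemma 2.** *Let $M\le\eta e^{t^2/8}$. The number $\mu=-\int\Psi\,d\gamma$ does not depend on the $x_m$, and $M\alpha\eta/2\le\mu\le1$. Moreover, $\Psi-\eta G\ge-e$ everywhere, and $\Psi-\eta G\ge0$ wherever $u_m\le t$ for all $m$.*

*Proof.* For a standard normal variable $Z$,

$$
\mu=M\alpha\{Es(Z-y_0)-2\eta\}-3\eta\alpha(M-1)/2 .
$$

The density of $Z$ exceeds $1/3$ on $[0,2y_0]$, and

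$$
\int_{-y_0}^{y_0}s(y)\,dy\ge\pi/\Omega-4t/\Omega^2\ge3/\Omega .
$$

Thus $Es(Z-y_0)\ge1/\Omega=4\eta$, which gives the lower bound on $\mu$. Also $\mu\le M\alpha\le1$.

Next,

$$
\Psi-\eta G=\sum_mG_m\{\eta-s(u_m-t-y_0)\}+3(1-\eta)\sum_{m<l}G_{ml}.
$$

We have $s(y)\le\eta$ for $|y|\ge y_0$. The $m$th term of the first sum is therefore nonnegative unless $t<u_m<t+1/t$, in which case it is at least $-e$. This proves the last assertion.

Separation gives $|t(x_m+x_l)/2|^2\le3t^2/4$. If $u_m,u_l>t$, it follows that

$$
G_{ml}\ge(\eta\alpha/M)e^{t^2-3t^2/8}=\eta e^{t^2/8}/M\ge1 .
$$

Suppose that exactly $d$ of the $u_m$ exceed $t$. Since $3(1-\eta)\ge e$, we obtain $\Psi-\eta G\ge-ed+ed(d-1)/2\ge-e$. $\square$

The third lemma describes samples from the hard body.

**Lemma 3.** *Let $n$ be large and $M\le\exp(n^{1/11})$. With probability at least $0.99$, the body (1) belongs to $\mathcal K_n$ and has the following property. If $X$ is uniform on $K$, or is standard Gaussian conditioned on $K$, then for every unit vector $u$,*

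$$
\operatorname{pr}(X\text{ is not deep})\le e^{-\sqrt n},\qquad\operatorname{pr}(|\langle\hat X,u\rangle|>1/4)\le e^{-\sqrt n}. \tag{B.1}
$$

*Proof.* Put $A=n/t^4$. Since $t^2=O(n^{1/11})$, we have $A\ge n^{3/4}$ for large $n$. With probability at least $1-Ne^{-A/2}\ge0.99$, all the vectors satisfy $|a_j|\le n^{1/2}(1+t^{-2})$. Fix such vectors. Then $K\in\mathcal K_n$.

Let $J$ be the intersection of the slabs in (1), and let $Y\sim N(0,I_n/n)$. The probability that $Y$ falls outside a given slab is at most $\exp\{-(t-2/t)^2/2\}\le e^2\alpha$. By Šidák's inequality,

$$
\operatorname{pr}(Y\in J)\ge\exp(-2e^2N\alpha)\ge e^{-A/60}.
$$

Let $f(r)$ be the fraction of the sphere of radius $r$ that lies in $J$. This function is nonincreasing. Two nonincreasing functions of $|Y|$ are nonnegatively correlated, and $\operatorname{pr}(|Y|\le1)\ge1/2$. Hence

$$
\operatorname{pr}(Y\in K_0)\ge e^{-A/60}/2. \tag{B.2}
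$$

For $r_0=1-1/(4t^2)$, we also have $e^{-A/60}\le e^{-A/32}+f(r_0)$. Consequently

$$
\operatorname{vol}(K_0)/\operatorname{vol}(B_n)\ge r_0^nf(r_0)\ge e^{-n/(2t^2)}. \tag{B.3}
$$

The event $|x|<1-t^{-2}$ has probability at most $e^{-A/2}$ under the law of $Y$, and at most $e^{-n/t^2}$ under the uniform law on $B_n$. The event $|\langle\hat x,u\rangle|>1/4$ has probability at most $2e^{-n/32}$ under both. Dividing by (B.2) or (B.3) gives (B.1). $\square$

### B.2. Proofs of the theorems

**Proof of Theorem 1.** We use the notation of Lemma 2 and set

$$
D=\frac{e^{t^2}}4,\qquad\beta=\frac{k\eta^5}{10^6t^2},\qquad r=\frac{\eta^2}{100t\beta^{1/2}},\qquad\Lambda=\frac{Mk\eta\beta}{100}.
$$

Then $r^{-2}=k\eta/100$. If $C$ is large enough, $\beta\ge\eta^{-2}\ge t^2$ and the protocol has at most $e^\Lambda$ leaves. We disregard nodes of probability zero.

*Part 1: an additive estimator.* For $g=(g_1,\dots,g_M)\in(\mathbb R^n)^M$, define

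$$
\begin{aligned}
\widehat\Psi_g(P)={}&\alpha\sum_m\Big\{2\eta\,U_{rt}1_P(g_m)-\int e^{-\mathrm i\omega y_0-\omega^2/2}\,U_{r(t+\mathrm i\omega)}1_P(g_m)\,\rho(d\omega)\Big\}\\
&+\frac{3\eta\alpha}M\sum_{m<l}U_{rt/\sqrt2}1_P\Big(\frac{g_m+g_l}{\sqrt2}\Big),\\
\nu_g(P)={}&\gamma(P)+\{\widehat\Psi_g(P)+\mu\gamma(P)\}/12 .
\end{aligned}
$$

The integral is taken in $L^4(\gamma)$, and is real because $\rho$ is symmetric. For almost every $g$, the function $\nu_g$ is additive on the finitely many sets that occur in the protocol. Since $U_\lambda1=1$, we have $\widehat\Psi_g(\mathbb R^n)=-\mu$ and $\nu_g(\mathbb R^n)=1$. The definition of $\nu_g$ involves no choice of directions.

Now fix separated unit vectors $x_1,\dots,x_M$, and let

$$
g_m=x_m/r+\xi_m,\qquad\xi_1,\dots,\xi_M\text{ independent with law }\gamma. \tag{B.4}
$$

Apply Lemma 1 to each term of $\widehat\Psi_g(P)$, with $p=t^2$ and $L=4\beta$. The vectors $\lambda h$ are $tx_m$, $(t+\mathrm i\omega)x_m$ and $t(x_m+x_l)/2$, respectively. In every case $|w|\le2\Omega\le L^{1/2}$ and $|\lambda|\le r/\eta$, so that $|\lambda|(pL)^{1/2}\le\eta/50$. Minkowski's inequality gives

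$$
\Big\|\widehat\Psi_g(P)-\int_P\Psi\,d\gamma\Big\|_p\le\frac{18\eta(1+2\eta)}{50}\Big(\int_PG\,d\gamma+2M\alpha e^{-4\beta}\Big).
$$

We have $18e(1+2\eta)/50\le1$ and $2M\alpha\eta\le4\mu$. By Markov's inequality, for each fixed $P$,

$$
\nu_g(P)\ge\int_P\Big(1+\frac{\mu+\Psi-\eta G}{12}\Big)d\gamma-\frac{\mu e^{-4\beta}}3 \tag{B.5}
$$

with probability at least $1-e^{-t^2}$. By Lemma 2, (B.5) has three consequences:

$$
\begin{aligned}
\nu_g(P)&\ge-e^{-4\beta}&&\text{always},\\
\nu_g(P)&\ge3\gamma(P)/4&&\text{if }\gamma(P)\ge e^{-3\beta},\\
\nu_g(P)&\ge(1+\mu/13)\gamma(P)&&\text{if }\gamma(P)\ge e^{-\beta}\text{ and }\max_mu_m\le t\text{ on }P.
\end{aligned}\tag{B.6}
$$

*Part 2: weights on the leaves.* The function $\nu_g$ may take negative values, so we convert it into nonnegative weights. Consider a node that splits the current set $P$ of some input into $P'$ and $P''$. Call the node *admissible* if

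$$
\nu_g(P)>0,\qquad\min\{\nu_g(P'),\nu_g(P'')\}\ge-\nu_g(P)/D .
$$

Assign a factor to the branch $P'$, and likewise to $P''$, as follows.

- If $\gamma(P)<e^{-\beta}$ or $\gamma(P')<e^{-3\beta}$, the factor is $\gamma(P')/\gamma(P)$.
- Otherwise, the factor is $\max\{\nu_g(P'),0\}/\nu_g(P)$ at an admissible node, and zero at any other node.

If $\gamma(P)<e^{-\beta}$, the two factors sum to one. If not, at most one factor is of the first kind, and it is at most $e^{-2\beta}\le1/D$. The factors of the second kind sum to at most $1+1/D$.

Let $w_g(R)$ be the product of the factors on the path to a leaf $R$. Since the depth is at most $D$,

$$
\sum_Rw_g(R)\le(1+2/D)^D\le e^2\qquad\text{for almost every }g. \tag{B.7}
$$

*Part 3: a certifying leaf has large weight.* Fix a certifying leaf $R=P_1\times\dots\times P_N$ with $\operatorname{pr}(R)\ge e^{-2\Lambda}$, together with its directions $x_m$. Let $\mathcal G_R$ be the set of $g$ for which (B.5) holds for both branches at every node on the path to $R$.

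At most $2D$ sets are involved, so $\mathcal G_R$ has probability at least $1/2$ under (B.4). The density of (B.4) with respect to $\gamma^{\otimes M}$ has second moment $e^{M/r^2}$. The Cauchy–Schwarz inequality therefore gives

$$
\gamma^{\otimes M}(\mathcal G_R)\ge e^{-M/r^2}/4=e^{-Mk\eta/100}/4. \tag{B.8}
$$

Take $g\in\mathcal G_R$. By (B.6), every node on the path with $\gamma(P)\ge e^{-\beta}$ is admissible. For each $j$, the steps with factors of the second kind form an initial segment of the steps concerning $a_j$. Let $P_j^*$ be the set at the end of this segment, with $P_j^*=\mathbb R^n$ if the segment is empty. Then $\gamma(P_j^*)\ge e^{-3\beta}$, and the factors telescope:

$$
\frac{w_g(R)}{\operatorname{pr}(R)}=\prod_{j=1}^N\frac{\nu_g(P_j^*)}{\gamma(P_j^*)}.
$$

By (B.6), each ratio is at least $3/4$. If $\gamma(P_j)\ge e^{-\beta}$, then $P_j^*=P_j$ and the ratio is at least $1+\mu/13$. Since $\prod_j\gamma(P_j)\ge e^{-2\Lambda}$, at most $2\Lambda/\beta$ indices have $\gamma(P_j)<e^{-\beta}$.

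For $0\le\mu\le1$, we have $\log(1+\mu/13)\ge\mu/14$ and $(4/3)(1+\mu/13)\le e^{1/2}$. Together with $N\mu\ge Mk\eta/2$, this gives

$$
\frac{w_g(R)}{\operatorname{pr}(R)}\ge\exp\Big(\frac{N\mu}{14}-\frac\Lambda\beta\Big)\ge\exp\Big\{Mk\eta\Big(\frac1{28}-\frac1{100}\Big)\Big\}. \tag{B.9}
$$

*Part 4: summation.* Integrate (B.7) with respect to $\gamma^{\otimes M}$, and apply (B.8) and (B.9). As $1/28-2/100>1/64$, the leaves considered in Part 3 have total probability at most $4e^2e^{-Mk\eta/64}$. The leaves with probability below $e^{-2\Lambda}$ have total probability at most $e^{-\Lambda}\le e^{-Mk\eta/64}$. Since $4e^2+1<31$, the theorem follows. $\square$

The remaining proofs use the following consequence of Theorem 1.

**Lemma 4.** *There is a universal $c_1>0$ such that the following holds for large $n$ and $M\le\exp(n^{1/11})$. Let $K$ be the random body (1). Suppose that an algorithm satisfies Condition 1 and makes at most $c_1Mn^2/\ell^{12}$ queries. The probability that $K\in\mathcal K_n$ and the algorithm outputs $M$ deep, separated points is at most*

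$$
31\cdot2^S\exp(-c_1Mn/\ell^3).
$$

*Proof.* Replace $W$ by an independent draw from $Q$. By Condition 1, this reduces the probability in question by a factor of at most $2^S$. After conditioning on this draw and on the internal randomness, it suffices to treat a deterministic algorithm without side information.

Append a query for each output point, and let $T$ be the resulting bound on the number of queries. Since $\ell^{12}=O(n^{12/11})$, we have $T\le2c_1Mn^2/\ell^{12}$ for large $n$.

Answer a query in $n^{1/2}B_n$ by testing the slab constraints in order, stopping at the first violation. Any other query is answered negatively without a test. This is a protocol with depth at most $TN\le e^{t^2}/4$ and at most $(N+1)^T\le e^{Tt^2}$ leaves. If the algorithm succeeds, its leaf is certifying, with the normalized outputs as directions.

Here $k=Ne^{-t^2/2}$ is of order $n/t^4$. The hypothesis $k\ge Ct^{16}$ holds because $t^{20}=O(n^{10/11})$. The hypothesis on $M$ holds because $t^2=100\log(nM)$. Finally, $Tt^2\le Mk^2/(Ct^{14})$ if $c_1$ is small enough. Theorem 1 now applies, and $k/t^2$ is of order $n/\ell^3$. $\square$

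**Proof of Theorem 2.** Fix a body with the properties in Lemma 3. We first show that the outputs are deep and separated with probability at least $0.49$.

Under Condition 2(a), this follows from (B.1) and a union bound, since $M^2e^{-\sqrt n}=o(1)$.

Under Condition 2(b), put $\varepsilon=(100M)^{-4}$. Taking $A'=\mathbb R^n$ shows that each output fails to be deep with probability at most $\varepsilon+e^{-\sqrt n}$. For $i\ne j$, let $\Delta=\mathcal L(X_i,X_j)-\pi_K^{\otimes2}$. Splitting functions into positive and negative parts and integrating over level sets gives $|\int f(x)g(y)\,d\Delta|\le4\varepsilon$ whenever $|f|,|g|\le1$.

Choose an even $d$ with $100M^2\le2^d<400M^2$, and apply Grothendieck's inequality to $\phi(x)=\hat x^{\otimes d}$. Together with (B.1), it gives

$$
\operatorname{pr}(\langle\hat X_i,\hat X_j\rangle>1/2)\le2^dE\langle\hat X_i,\hat X_j\rangle^d\le2^d(4^{-d}+e^{-\sqrt n}+8\varepsilon)\le\frac1{50M^2}.
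$$

A union bound proves the claim in this case too.

Suppose that the expected number of queries is at most $cMn^2/\ell^{12}$ for every $K\in\mathcal K_n$. Stop the algorithm at ten times this number. By Markov's inequality and Lemma 3, the event in Lemma 4 has probability at least $0.99\times0.39>1/3$. If $c\le c_1/10$ and $S\le cMn/\ell^3$, Lemma 4 bounds this probability by $o(1)$, a contradiction. $\square$

**Proof of Theorem 3.** Take $M=n+\lceil S\rceil$, so that $M\le\exp(n^{1/11})$ and $\ell\le3\log(n+S)$. Suppose that the sampler uses at most $T$ queries in expectation on every $K\in\mathcal K_n$. Run it independently $8M$ times with the same $W$, and query every output. Return $M$ deep, separated outputs if there are that many.

Fix a body with the properties in Lemma 3. With probability at least $1/3$, the distance between $\mathcal L(X\mid W)$ and $\pi_K$ is at most $3/4$. Given such a $W$, couple the runs independently with independent samples from $\pi_K$, so that each pair agrees with probability at least $1/4$.

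As $M\ge n$, at least $M$ pairs agree with probability $1-o(1)$. By (B.1), the $8M$ exact samples are deep and separated with probability $1-o(1)$. The procedure therefore succeeds with probability at least $1/3-o(1)$.

Stopping the runs once they exceed $80MT$ queries in total loses at most $1/10$ in probability. We obtain an algorithm with at most $80MT+8M$ queries for which the event in Lemma 4 has probability at least $1/5$. Since $S\le M=o(Mn/\ell^3)$, that lemma forces $80T+8>c_1n^2/\ell^{12}$. The right-hand side tends to infinity, and the result follows. $\square$

**Proof of Theorem 4.** The last two proofs use the target only through (B.1), which Lemma 3 establishes for both distributions. $\square$

**Proof of Corollary 1.** Add one exact sample to the side information. For either target its size is $O(n\log n)$. In the Gaussian case, this follows on taking $Q=\gamma$ and using $\gamma(K)\ge\gamma(B_n)\ge e^{-O(n\log n)}$.

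Take $M=n^2+\lceil S\rceil$, so that the restrictions on $M$ and on the side information in Theorem 2 hold. Start the chain at the exact sample, and record $M$ states at intervals of $b=\lceil4\delta^{-1}\log(100M)\rceil$ steps. The chain is stationary. The covariance of indicator functions of two distinct recorded states has absolute value at most $(1-\delta)^b\le(100M)^{-4}$, so Condition 2(b) holds.

The expected number of queries is at most $Mbq$. Theorem 2, or Theorem 4, gives $bq\ge cn^2/\log^{12}(nM)$, which proves the claim. $\square$

## References

Braverman, M., Garg, A., Ma, T., Nguyen, H. L. & Woodruff, D. P. (2016). Communication lower bounds for statistical estimation problems via a distributed data processing inequality. In *Proc. 48th ACM Symp. Theory of Computing*.

Chewi, S., de Dios Pont, J., Li, J., Lu, C. & Narayanan, S. (2023). Query lower bounds for log-concave sampling. arXiv:2304.02599.

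Cousins, B. & Vempala, S. (2018). Gaussian cooling and $O^*(n^3)$ algorithms for volume and Gaussian volume. *SIAM J. Comput.* **47**. arXiv:1409.6011.

Dyer, M., Frieze, A. & Kannan, R. (1991). A random polynomial-time algorithm for approximating the volume of convex bodies. *J. ACM* **38**.

Gavinsky, D., Kempe, J., Kerenidis, I., Raz, R. & de Wolf, R. (2008). Exponential separation for one-way quantum communication complexity, with applications to cryptography. *SIAM J. Comput.* **38**.

Kannan, R., Lovász, L. & Simonovits, M. (1997). Random walks and an $O^*(n^5)$ volume algorithm for convex bodies. *Random Struct. Algor.* **11**.

Kerger, P. (2026). Closing the oracle-complexity gap in derivative-free convex optimization: a near-quadratic lower bound from exact function values. arXiv:2607.13335.

Klartag, B. (2023). Logarithmic bounds for isoperimetry and slices of convex sets. *Ars Inveniendi Analytica*.

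Klauck, H., Špalek, R. & de Wolf, R. (2007). Quantum and classical strong direct product theorems and optimal time-space tradeoffs. *SIAM J. Comput.* **36**. The standard step in Lemma 4 and Theorem 3, in which stored information is guessed and paid for by a direct product bound, can be found here.

Kook, Y., Vempala, S. & Zhang, M. (2024). In-and-Out: algorithmic diffusion for sampling convex bodies. In *Adv. Neural Info. Proces. Syst.* **37**.

Krivine, J.-L. (1979). Constantes de Grothendieck et fonctions de type positif sur les sphères. *Adv. Math.* **31**.

Langford, J. & Shawe-Taylor, J. (2002). PAC-Bayes and margins. In *Adv. Neural Info. Proces. Syst.* **15**.

Liu, Y. P., Peng, R., Stepin, A. & Tang, C. (2026). Near-optimal oracle bounds for isotropic rounding. arXiv:2610.06706.

Lovász, L. & Vempala, S. (2006). Simulated annealing in convex bodies and an $O^*(n^4)$ volume algorithm. *J. Comput. Syst. Sci.* **72**.

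Nazarov, F. (2003). On the maximal perimeter of a convex set in $\mathbb R^n$ with respect to a Gaussian measure. In *Geometric Aspects of Functional Analysis*, Lecture Notes in Math. **1807**.

Nelson, E. (1973). The free Markoff field. *J. Funct. Anal.* **12**.

Rademacher, L. & Vempala, S. (2008). Dispersion of mass and the complexity of randomized geometric algorithms. *Adv. Math.* **219**. arXiv:cs/0608054.

Šidák, Z. (1967). Rectangular confidence regions for the means of multivariate normal distributions. *J. Am. Statist. Assoc.* **62**.

Vempala, S. (2026). A nearly quadratic lower bound for linear optimization over convex bodies in the membership oracle model. arXiv:2609.30215.
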